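# Generic turnpikes are steady or periodic: the $C^2$ Mañé conjecture in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Mañé's conjecture in the $C^2$ topology on closed manifolds of any dimension: for an open and dense set of potentials, the Mañé set of a Tonelli Lagrangian is one hyperbolic equilibrium or one hyperbolic periodic orbit. This was known for surfaces. The proof also applies to nonlinear control-affine systems with controllable linearizations. It follows that, for an open and dense set of running costs, all long optimal trajectories satisfy a global turnpike estimate around one steady state or one periodic orbit. No smallness, dissipativity or convexity in the state is assumed.

## 1. Introduction

Trélat and Zuazua [TZ] proved that long optimal trajectories of a nonlinear control problem, and their costates, stay exponentially close to an optimal steady state. Their theorem is local: it assumes a sign condition on a Hessian at the steady state, and terminal data close to it. Globally, the best long-run regime can be steady, periodic, quasi-periodic or chaotic. We show that generically only the first two occur, and that the turnpike estimate is then global.

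### Setting

We minimize $\int(\ell(x,u)+V(x))\,dt$ over trajectories in a state space $M$, in two cases.

**Case I.** $M$ is a closed connected manifold, $\dot x=u$, and $\ell:TM\to\mathbb R$ is a Tonelli Lagrangian: it is $C^2$, superlinear in $u$, and $\partial^2_u\ell>0$.

**Case II.** $M=\mathbb R^n$, controls are locally square integrable with values in $\mathbb R^m$, and
$$\dot x=f(x,u)=f_0(x)+G(x)u,\qquad \ell(x,u)=g(x)+\tfrac12|u|^2 .$$
Here $f_0,G,g$ are $C^2$ and $g\to+\infty$ at infinity. We assume:

* **(H1)** Any point can be steered to any other in some time.
* **(H2)** The linearized system along any trajectory is controllable on any time interval. Equivalently, a solution of $\dot\eta=-\partial_xf(x,u)^\top\eta$ with $G(x)^\top\eta\equiv0$ on an interval is zero.
* **(H3)** Trajectories of bounded duration, bounded cost and bounded endpoints stay in a bounded set.

Condition (H3) is automatic if $f_0$ and $G$ grow at most linearly. Examples are linear systems satisfying the Kalman condition, and systems $\ddot y=F(y,\dot y)+u$ with $F$ of at most linear growth. The coercive cost $g$ is arbitrary.

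The potential $V$ belongs to the Banach space $\mathcal V$ of $C^2$ functions on $M$ that are bounded together with their first two derivatives. Its norm is $\|\cdot\|$.

Let $h^V_T(a,b)$ be the least cost of going from $a$ to $b$ in time $T$. Let $\lambda(V)$ be the infimum of the mean cost over closed trajectories. Then $|\lambda(V)-\lambda(V')|\le\|V-V'\|$. Put
$$H(x,p)=\max_u\,(p\cdot\dot x-\ell(x,u)),\qquad H_V=H-V .$$
These Hamiltonians are $C^2$. An orbit of $H_V$ defines a trajectory, whose control is a $C^1$ function of $(x,p)$.

The **Mañé set** $\mathcal N_V\subset T^*M$ is the union of the bounded complete orbits of $H_V$ with the following property: every segment minimizes $\int(\ell+V-\lambda(V))$ among trajectories with the same endpoints and any duration. In Case I this is the usual Mañé set. It contains the Aubry set and the Mather set.

A *closed orbit* is an equilibrium or a periodic orbit. Hyperbolicity of a periodic orbit is meant within its energy level.

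### Results

**Theorem A.** *In both cases, the set $\mathcal O$ of potentials $V$ for which $\mathcal N_V$ is a single hyperbolic closed orbit is open and dense in $\mathcal V$.*

**Theorem B (global turnpike).** *Let $V\in\mathcal O$ and $\Gamma=\mathcal N_V$. Then $\Gamma$ is the only steady or periodic regime with mean cost $\lambda(V)$. For every compact $K\subset M$ there are $C,\nu,\tau>0$ with the following property. For $T\ge\tau$ and $a,b\in K$, optimal trajectories from $a$ to $b$ in time $T$ exist, and each of them, with its costate $p$, satisfies for $0\le t\le T$*
$$\operatorname{dist}\big((x(t),p(t)),\Gamma\big)\le
\begin{cases}C\,(e^{-\nu t}+e^{-\nu(T-t)})&\text{if $\Gamma$ is an equilibrium,}\\ C\,(e^{-\nu t}+e^{-\nu(T-t)}+T^{-1})&\text{if $\Gamma$ is periodic.}\end{cases}$$

The same bounds follow for the control. They apply to any terminal conditions that keep the endpoints bounded.

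**Corollary C.** *In Case I, for $V$ in a residual subset of $C^2(M)$, there is an open and dense set of classes $[\omega]\in H^1(M,\mathbb R)$ for which the Mañé set of $\ell+V-\omega$ is a single hyperbolic closed orbit.*

Three examples show that the form of these statements is forced.

* *Genericity is needed.* For $\ell=\frac12|u-\alpha|^2$ on a torus of dimension at least two, with $\alpha$ rationally independent, no closed trajectory is optimal.
* *The periodic alternative is needed.* Take $\dot x_1=x_2$, $\dot x_2=-x_1+u$ and $g=(|x|^2-1)^2$. The unit circle costs $0$, while steady states cost at least $7/16$. So no small $V$ makes a steady state optimal.
* *The term $T^{-1}$ is needed.* Take $\ell=\frac12(u-1)^2$ on $\mathbb R/\mathbb Z$, $a=b$ and $T\in\mathbb N+\frac12$. Then $\Gamma=\{p=0\}$, and optimal trajectories have $|p|=1/(2T)$.

### Previous results

Mañé [Ma1, Ma2] conjectured that the minimizing set of a generic Lagrangian is a closed orbit, and also proposed a version with varying cohomology class. Case I of Theorem A and Corollary C are the $C^2$ forms of these two conjectures. The best previous results were these.

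* Figalli and Rifford [FR] proved density in the $C^1$ topology. They also closed Aubry sets by $C^2$-small potentials, assuming that a sufficiently smooth critical subsolution exists.
* Contreras, Figalli and Rifford [CFR] proved $C^2$-generic hyperbolicity of Aubry sets on surfaces.
* Contreras [Co2] closed hyperbolic Mañé sets, and deduced the $C^2$ conjecture on surfaces.

To our knowledge the $C^2$ conjecture was open in every dimension at least three. We prove nothing about the $C^k$ topologies with $k>2$.

In control theory, Trélat [Tr] made the estimate of [TZ] global by adding strict dissipativity to its hypotheses. Another global result [EGPZ] assumes that the cost tracks a steady state. Zaslavski [Za] proved generic turnpike theorems for variational problems; in the autonomous case the turnpike there is an unspecified compact set, with no rate. See [TZ2] for a survey. Corrections of order $1/T$ caused by a neutral direction appear in [Tr] and [CZ].

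### The idea

The proof for surfaces first makes the Aubry set hyperbolic and then uses shadowing. We do neither. We perturb twice, each time by a shallow channel $\varepsilon\operatorname{dist}(\cdot,\gamma)^2$ around a closed curve $\gamma$.

The first curve comes from a closest return, of duration $T$. This channel need not trap the new minimizers. However, they can leave it only a bounded number of times per period. Inside the channel an exponential turnpike estimate holds, so two passages through the same long stretch come exponentially close. The perturbed problem therefore has a return of duration $O(T)$ and size at most $e^{-cT^{2/3}}$.

From such a return we extract a second curve, whose closing error is much smaller than its distance to itself. The channel around this curve traps the minimizers, and the same turnpike estimate makes them periodic.

The first perturbation, together with the turnpike estimate in a channel, is the main new ingredient. Trapping near a well-separated orbit comes from ergodic optimization [YH, Co1, Co2]. The selection in Proposition 8 is a variant of the cutting procedure of [HLMXZ]. Morris [Mo] combined a preliminary perturbation with Baire's theorem to obtain generic zero entropy. Section 2 is standard weak KAM theory [Mat, Fa], written so as to cover Case II.

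## 2. Preliminaries

Embed $M$ in a hyperplane of a Euclidean space $\mathbb E$, and let $\mathbf n$ be a unit normal to that hyperplane. Identify covectors with tangent vectors. Then $T^*M\subset\mathbb E^2$, with Liouville form $p\cdot dx$. Orbits are written $Z=(x,p)$ or $Y=(y,q)$. Along them, $\ell=p\cdot\dot x-H$. Fix a point $x_*\in M$.

**Lemma 1.** *The following hold uniformly for $\|V\|\le R$.*

*(a) For each compact $K\subset M$ there are $\tau_K\ge1$, $C_K$ and a compact $\hat K\subset T^*M$ with this property. For $a,b\in K$ and $T\ge\tau_K$, minimizers for $h^V_T(a,b)$ exist, each lifts to a unique orbit of $H_V$, this orbit lies in $\hat K$, and*
$$|h_T^V(a,b)-\lambda(V)T|\le C_K.\tag{1}$$

*(b) The sets $\mathcal N_V$ lie in a common compact set.*

*(c) Let $(x,p)$ be an orbit of $H_V$ on $[0,1]$ lying in a given compact set. If $\rho=|a-x(0)|+|b-x(1)|$ is small, there is a trajectory from $a$ to $b$ in time $1$, within $C\rho$ of $x(\cdot)$, whose cost exceeds that of $x(\cdot)$ by at most*
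$$p(1)\cdot(b-x(1))-p(0)\cdot(a-x(0))+C\rho^2 .$$

*Proof.* We prove (1) last.

*Case I.* Existence, lifting and compactness are Tonelli's theorem and the a priori compactness of minimizers [Mat, Fa]. For (c), project the curve $x(t)+(1-t)(a-x(0))+t(b-x(1))$ to $M$. Then use the first variation formula and Taylor's theorem.

*Case II.* By (H2), the endpoint map $(x(0),u)\mapsto(x(0),x(t))$ is a $C^1$ submersion on its open domain in $\mathbb R^n\times L^2$. So the set of $(a,b,t)$ with $h^V_t(a,b)<\infty$ is open, and $h^V$ is locally bounded above on it. The durations of loops at $x_*$ form a nonempty open semigroup, which contains a half-line. Concatenating loops and using (H1) gives
$$h^V_t(a,b)\le Bt+C'_K\qquad(a,b\in K,\ t\ge\tau_K),$$
with $B$ independent of $K$. Minimizers exist by (H3) and the direct method.

We may assume that $K$ contains $K_0=\{g\le B+R+1\}$. An excursion of a minimizer outside $K$ costs at least $B+1$ per unit time, so it lasts at most $\max(\tau_K,C_K')$. Hence each unit time interval lies in an interval of bounded length and bounded cost, at whose ends the minimizer is in $K$. By (H3), $x$ is bounded. Also $u$ is bounded in $L^2$ on unit intervals.

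The multiplier rule gives a unique $p$ with $u=G^\top p$ and $\dot p=-\partial_xf^\top p+\nabla(g+V)$. Suppose $\max|p|$ were unbounded over such unit intervals. Divide $p$ by this maximum and pass to a limit, weakly in $u$ and uniformly in the other variables. The limit contradicts (H2). This gives $\hat K$.

An orbit in $\mathcal N_V$ costs at most $Bt+O(1)$ in time $t$. So it visits $K_0$ at arbitrarily large positive and negative times, and (b) follows.

The data $(x(0),u)$ in (c) form a relatively compact subset of the domain of the endpoint map. The submersion property therefore gives a trajectory $(x',u')$ from $a$ to $b$ with $\|x'-x\|_\infty+\|u'-u\|_2\le C\rho$. The function $p\cdot f-\ell-V$ has $u$-derivative $0$ and $x$-derivative $-\dot p$ along the orbit. By Taylor's theorem the costs differ by $[p\cdot(x'-x)]_0^1+O(\rho^2)$.

*Proof of (1).* The lower bound on $h^V_T$ follows by closing up a minimizer in bounded time and at bounded cost. Following a nearly optimal closed trajectory shows that $\limsup h^V_t(x_*,x_*)/t\le\lambda(V)$. For large $j$, cut a minimizer for $h^V_{jT}(x_*,x_*)$ into $j$ pieces of duration $T$. One piece costs at most $\lambda(V)T+1$, and its ends lie in a fixed compact set. Join them to $a$ and $b$ in a fixed time, and enlarge $\tau_K$. ∎

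By Lemma 1, the function
$$w_V(x)=\liminf_{t\to\infty}\,\big(h^V_t(x_*,x)-\lambda(V)t\big)$$
is finite and locally Lipschitz. Every trajectory satisfies
$$w_V(y(t_2))-w_V(y(t_1))\le\int_{t_1}^{t_2}(\ell+V-\lambda(V)).$$
Let $\Lambda_V\subset\mathcal N_V$ be the union of the bounded complete orbits of $H_V$ for which equality always holds.

When studying a given potential, we absorb it into $\ell$ and subtract a constant. We may thus assume that it is $0$ and that $\lambda(0)=0$. We then write $w,\Lambda,\mathcal N$, and define the **defect** of a trajectory by
$$\mathcal D(y;t_1,t_2)=\int_{t_1}^{t_2}\ell\;-\;w(y(t_2))+w(y(t_1))\ \ge0 .$$
For a further potential $V\ge0$ put $\mathcal D^V=\mathcal D+\int V(y)\,dt$. Note that $\mathcal D^V$ uses the unperturbed function $w$. Both quantities are additive in the time interval.

**Lemma 2.** *Consider orbits in a fixed compact subset of $T^*M$. The following hold, with constants that are uniform when the potentials involved, including the absorbed one, stay bounded in $\mathcal V$.*

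*(a) An orbit $Y$ of $H$ satisfies $H(Y)^2\le C\,\mathcal D(y;0,2)$.*

*(b) The sets $\Lambda\subset\mathcal N$ are nonempty, compact, and contained in $\{H=0\}$. The map $V\mapsto\mathcal N_V$ is upper semicontinuous.*

*(c) If $(x,p)\in\Lambda$ and $y$ is near $x$, then $|w(y)-w(x)-p\cdot(y-x)|\le C|y-x|^2$. Hence, for an orbit in $\Lambda$, the trajectory of Lemma 1(c) has defect at most $C\rho^2$.*

*(d) Let $V\ge0$, let $Y=(y,q)$ be an orbit of $H_V$, and let $(x,p)\in\Lambda$. If $|y(0)-x|\le\rho$ and $\mathcal D^V(y;0,1)\le\rho^2$, then $|q(0)-p|\le C\rho$.*

*(e) On $\Lambda$, $p$ is a $C$-Lipschitz function of $x$. On an orbit of $\Lambda$ other than an equilibrium, $\dot x$ never vanishes.*

*Proof.* (a) For small $|\theta|$, join $y(0)$ to $y(1+\theta)$ in time $1$ by Lemma 1(c). We have
$$q(1)\cdot(y(1+\theta)-y(1))=\int_1^{1+\theta}\ell+\theta H(Y)+O(\theta^2).$$
The new trajectory has nonnegative defect, so $0\le\mathcal D(y;0,2)+\theta H(Y)+C\theta^2$. Take $\theta=-cH(Y)$ with $c$ small.

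(b) By (1), long minimizers have bounded total defect. They therefore contain arbitrarily long pieces of arbitrarily small defect, and a limit of such pieces lies in $\Lambda$. The set $\Lambda$ is closed because $w$ is continuous. Segments of an orbit in $\mathcal N$ minimize the defect, so its total defect is finite. Then (a) gives $H=0$.

Let $V_j\to V$, and let orbits $Z_j$ in $\mathcal N_{V_j}$ converge to $Z$. Suppose some trajectory did strictly better than $x|_{[t_1,t_2]}$. Extend it by joining $x_j(t_1-1)$ to $x(t_1)$ and $x(t_2)$ to $x_j(t_2+1)$ with Lemma 1(c). For large $j$ the result does strictly better than $x_j$, which is impossible. So $Z$ lies in $\mathcal N_V$. With Lemma 1(b), this gives compactness and semicontinuity.

(c) Apply Lemma 1(c) to the orbit through $(x,p)$ on $[-1,0]$, moving its final point to $y$. Nonnegativity of the defect gives the upper bound on $w(y)$. Moving the initial point on $[0,1]$ gives the lower bound.

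(d) We may assume $\rho$ is small. For $a\in M$ with $|a-y(0)|\le\rho$, join $a$ to $y(1)$ by Lemma 1(c). This trajectory has $\mathcal D^V\ge0$. Together with (c), this gives
$$q(0)\cdot(a-y(0))\le w(a)-w(y(0))+C\rho^2\le p\cdot(a-y(0))+C\rho^2 .$$
So the component of $q(0)-p$ tangent to $M$ at $y(0)$ is $O(\rho)$. Its normal component is $O(\rho)$ because $p\in T_xM$.

(e) The first claim is (d) with $V=0$. If $\dot x(0)=0$, it gives $|\dot x(t)|\le C|x(t)-x(0)|$. Then $x$ is constant, and so is $p$. ∎

## 3. A linear turnpike inequality

Fix $\varepsilon>0$ and an orbit $Z=(x,p)$ in $\Lambda$. Let $\Pi_t$ be the orthogonal projection of $\mathbb E$ onto $\dot x(t)^\perp$; for an equilibrium it is the identity. Put
$$U_t(y)=\varepsilon\,|\Pi_t(y-x(t))|^2 .$$
Then $Z$ is also an orbit of the time-dependent Hamiltonian $H-U_t$.

An **$\varepsilon$-Jacobi field** is a solution $\zeta=(\xi,\eta)$ of the linearization of this system along $Z$ that satisfies $dH(\zeta)\equiv0$. The velocity $\dot Z$ is one. Write $[\zeta(t)]=\operatorname{dist}(\zeta(t),\mathbb R\dot Z(t))$.

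**Lemma 3.** *Every $\varepsilon$-Jacobi field satisfies*
$$\varepsilon\int_{t_1}^{t_2}|\Pi_t\xi(t)|^2dt\le C\big([\zeta(t_1)]^2+[\zeta(t_2)]^2\big),\tag{2}$$
*with $C$ independent of $t_1<t_2$. If $\Pi_t\xi\equiv0$, then $\zeta$ is a multiple of $\dot Z$.*

*Proof.* Let $(x^\sigma,p^\sigma)$ be a $C^1$ family of orbits of $H-U_t$ on $[t_1,t_2]$, equal to $Z$ at $\sigma=0$ and with derivative $\zeta$ there. Each $x^\sigma$ is an admissible trajectory, because $U_t$ does not depend on $p$. The first variation formula reads
$$\frac{d}{d\sigma}\int_{t_1}^{t_2}(\ell+U_t)\,dt=p^\sigma\cdot\partial_\sigma x^\sigma\Big|_{t_1}^{t_2}.$$
Integrate in $\sigma$. Since $\mathcal D(x)=0$ and $\mathcal D(x^\sigma)\ge0$, we obtain
$$\int_{t_1}^{t_2}U_t(x^\sigma)\,dt\le J_{t_2}(\sigma)-J_{t_1}(\sigma),\tag{3}$$
where
$$J_t(\sigma)=\int_0^\sigma p^{\varsigma}(t)\cdot\partial_\varsigma x^{\varsigma}(t)\,d\varsigma-w(x^\sigma(t))+w(x(t)).$$

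Fix $t$. Write $\zeta(t)=\theta\dot Z(t)+\zeta^\circ$, where $\zeta^\circ=(\xi^\circ,\eta^\circ)$ and $|\zeta^\circ|=[\zeta(t)]$. Put $\hat x=x(t+\sigma\theta)$, so that $x^\sigma-\hat x=\sigma\xi^\circ+o(\sigma)$. Up to errors $o(\sigma^2)$,
$$\begin{aligned}
\int_0^\sigma p^\varsigma\cdot\partial_\varsigma x^\varsigma\,d\varsigma&=p\cdot(x^\sigma-x)+\tfrac12\sigma^2\,\eta\cdot\xi,\\
w(\hat x)-w(x)&=p\cdot(\hat x-x)+\tfrac12\sigma^2\theta^2\,\dot p\cdot\dot x,\\
w(x^\sigma)-w(\hat x)&=p\cdot(x^\sigma-\hat x)+\sigma^2\theta\,\dot p\cdot\xi^\circ+O(\sigma^2|\xi^\circ|^2).
\end{aligned}$$
The second line uses $\frac d{dt}w(x)=\ell=p\cdot\dot x$ along $Z$. The third is Lemma 2(c) at $Z(t+\sigma\theta)$. Subtracting,
$$\sigma^{-2}J_t(\sigma)=\tfrac12\eta^\circ\cdot\xi^\circ+\tfrac\theta2(\eta^\circ\cdot\dot x-\dot p\cdot\xi^\circ)+O(|\xi^\circ|^2)+o(1).$$
The expression in parentheses is $dH(\zeta^\circ)=0$. Dividing (3) by $\sigma^2$ and letting $\sigma\to0$ proves (2).

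Now suppose $\Pi_t\xi\equiv0$. In canonical coordinates, $\zeta=\theta(t)\dot Z+(0,\tilde\eta)$, where we take $\theta=0$ at an equilibrium. The linearized equation gives $H_{pp}\tilde\eta=\dot\theta\dot x$, and $dH(\zeta)=0$ gives $\tilde\eta\cdot\dot x=0$. Since $H_{pp}\ge0$, it follows that $H_{pp}\tilde\eta=0$ and $\dot\theta=0$.

In Case I this means $\tilde\eta=0$. In Case II it means $G^\top\tilde\eta=0$. The remaining linearized equation is then $\dot{\tilde\eta}=-\partial_xf^\top\tilde\eta$, so $\tilde\eta=0$ by (H2). ∎

## 4. Channels

In this section **$\Lambda$ contains no closed orbit**, and $\varepsilon\in(0,1]$ is fixed. Constants may depend on $\ell$, the dynamics and $\varepsilon$. They do not depend on the channel or on the adapted potential, both defined below.

By Lemma 2(e) and compactness, speeds on $\Lambda$ are bounded below and accelerations are bounded. Also, for each $T_0$, the quantity $|x(T)-x(0)|$ has a positive minimum over orbits in $\Lambda$ and $1\le T\le T_0$. The same compactness argument and Gronwall's inequality give
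$$|x(s)-x(t)|\ge c|s-t|\quad(|s-t|\le2),\qquad |Z(s+T)-Z(s)|\le Ce^{C|s|}\,|x(T)-x(0)|.\tag{4}$$

### The closed curve

A **return** is an orbit $Z$ in $\Lambda$ together with a time $T\ge1$. Its **size** is $\delta=|x(T)-x(0)|>0$. We consider only returns of small size. By the above, $T\to\infty$ as $\delta\to0$.

Fix a smooth function $\chi$ equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Fix a smooth bump function equal to $1$ on $[0,1]$ and supported in $(-1,2)$, and let $\beta$ be its $T$-periodization. Define
$$\gamma(s)=x(s)+\chi(s)\big(x(s+T)-x(s)\big)+\delta\beta(s)\,\mathbf n,\qquad 0\le s\le T.$$
The last term lifts the closing segment off $M$, so that it avoids the other strands.

The curve $\gamma$ extends to a $T$-periodic $C^2$ curve in $\mathbb E$, equal to $x$ on $[2,T-1]$. By (4),
$$|\gamma-x|+|\dot\gamma-\dot x|\le C\delta\ \text{ on }[-2,T+2],\qquad|\ddot\gamma|\le C,\qquad |\gamma(s)-\gamma(t)|\ge c|s-t|\ \text{ for }|s-t|\le2.\tag{5}$$

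We say that the return defines a **channel of width $r$** if $\delta\le10r$ and
$$|\gamma(s)-\gamma(t)|\ge10r\quad\text{whenever }\operatorname{dist}_{\mathbb R/T\mathbb Z}(s,t)\ge1.\tag{6}$$
All statements below hold for $r$ smaller than a constant.

### The potential

Let $d(y)=\operatorname{dist}(y,\gamma)$, and suppose $d(y)<3r$. By (5) and (6), the parameters $s$ with $|\gamma(s)-y|<5r$ lie in an interval of length $O(r)$. On this interval $|\gamma(s)-y|^2$ is strictly convex. So there is a unique nearest parameter $S(y)\in\mathbb R/T\mathbb Z$.

By the implicit function theorem, $S$ is $C^1$ and $d^2$ is $C^2$ on $\{d<3r\}$. With $\gamma$ and $\dot\gamma$ evaluated at $S(y)$,
$$\nabla S=\frac{\dot\gamma}{|\dot\gamma|^2}+O(r),\qquad\nabla d^2=2(y-\gamma),\qquad\nabla^2d^2=2\Big(I-\frac{\dot\gamma\otimes\dot\gamma}{|\dot\gamma|^2}\Big)+O(r).\tag{7}$$

Fix a smooth nondecreasing function $\psi$ on $[0,\infty)$ with $\psi(t)=t$ on $[0,1]$, $\psi(t)\le t$ everywhere, and $\psi=2$ on $[4,\infty)$. On $M$, define
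$$W=\varepsilon r^2\psi(d^2/r^2).$$
By (7),
$$\|W\|\le C_0\varepsilon,\qquad|\nabla W|\le Cr,\qquad\varepsilon\min(d,r)^2\le W\le\varepsilon d^2,\tag{8}$$
where $C_0$ is independent of $\varepsilon$ as well as of the channel.

A potential $V$ is **adapted** to the channel if $V\ge W$ and $\|V-W\|\le\delta^2/T$. The adapted potentials contain an open ball of $\mathcal V$, centered at $W+\delta^2/(2T)$. They are bounded in $\mathcal V$, so the constants of Section 2 are uniform over them. In particular, the sets $\Lambda_V$ are Lipschitz graphs with a uniform constant.

### Three estimates

**Lemma 4 (budget).** *If $V$ is adapted and $Y$ is an orbit in $\mathcal N_V$, then for all $t_1<t_2$,*
$$\mathcal D^V(y;t_1,t_2)\le C\delta^2\Big(1+\frac{t_2-t_1}T\Big).$$

*Proof.* Follow $x$ on $[0,T-1]$, then go to $x(0)$ in time $1$ using Lemma 2(c). This gives a $T$-periodic trajectory $\bar x$ that stays within $C\delta$ of $\gamma$ and equals $\gamma$ on $[2,T-1]$. Hence $\mathcal D^V(\bar x;0,T)\le C\delta^2$, and
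$$0\le\lambda(V)\le C\delta^2/T.\tag{9}$$

Let $\mathcal B=\{y\in M:d(y)\le\delta/10\}$. Any two points of $\mathcal B$ are joined by a trajectory with $\mathcal D^V\le C\delta^2$. Indeed, we get onto $\bar x$ in time $1$ by Lemma 2(c), follow $\bar x$ for at most one period, and get off in the same way.

Put $F(t_1,t_2)=\mathcal D^V(y;t_1,t_2)-\lambda(V)(t_2-t_1)$. Since $Y$ lies in $\mathcal N_V$ and $\lambda(V)\ge0$, this is at most the value of $\mathcal D^V$ on any trajectory from $y(t_1)$ to $y(t_2)$. So $F$ is bounded above, and $F(t_1,t_2)\le C\delta^2$ when $y(t_1),y(t_2)\in\mathcal B$.

Since $T$ is large, (8) and (9) give $V-\lambda(V)\ge\varepsilon\delta^2/200$ outside $\mathcal B$. So $F$ grows at least at this rate while $y$ is outside $\mathcal B$. Therefore $y$ visits $\mathcal B$ at arbitrarily large positive and negative times. Moreover, extending $[t_1,t_2]$ to the nearest visits on each side does not decrease $F$. Thus $F\le C\delta^2$ always, and (9) concludes the proof. ∎

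**Lemma 5 (leaving is expensive).** *There is $\kappa>0$ with the following property. Let $V$ be adapted, let $Y$ be an orbit in $\mathcal N_V$, and suppose*
$$\mathcal D^V(y;t-1,t+1)\le\kappa r^2.\tag{10}$$
*Then $d(y(t))<r/2$. With $s=S(y(t))$ taken in $[0,T)$, we also have*
$$|Y(t)-Z(s)|+|\dot y(t)-\dot\gamma(s)|\le Cr,\qquad\frac d{dt}S(y(t))=1+O(r).$$

*Proof.* Let $\theta\in(0,1)$ be chosen below, and put $\kappa=\varepsilon\theta/32$. By (8) and (10), there is $t_0\in[t-\theta,t]$ with $d(y(t_0))<r/4$. Let $s_0=S(y(t_0))\in[0,T)$.

By (5), $|y(t_0)-x(s_0)|\le Cr$. Lemma 2(d) then gives $|Y(t_0)-Z(s_0)|\le Cr$. The vector fields of $H$ and $H_V$ differ by $O(r)$. So Gronwall's inequality and (5) give
$$|\dot y(t_0+\tau)-\dot\gamma(s_0+\tau)|\le C_1r\qquad(0\le\tau\le1),$$
with $C_1$ independent of $\theta$. Hence $d(y(t))<r/4+C_1\theta r$. Choose $\theta<1/(4C_1)$.

The other claims follow from Lemma 2(d) at time $t$, together with (5) and (7). ∎

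When (10) holds, we say that $Y$ is **in the channel** at time $t$.

**Lemma 6 (exponential turnpike in a channel).** *There is $N_0$ with the following property. Let $V$ be adapted, and let $Y,Y'$ be orbits in $\Lambda_V$ that are in the channel at all times of $[-N,N]$. If $S(y(0))=S(y'(0))$, then*
$$|y(0)-y'(0)|\le2^{-\lfloor N/N_0\rfloor}\,r .$$

*Proof.* Call times $t,t'$ *matched* if $S(y(t))=S(y'(t'))$. At matched times in the channel, $|y(t)-y'(t')|<r$. So the lemma follows by iterating this claim.

*Claim.* There are $N_0$ and $r_0$ such that, if $r\le r_0$ and the hypotheses hold with $N=N_0$, then some matched $t,t'\in[-N_0,N_0]$ satisfy $|y(t)-y'(t')|\ge2|y(0)-y'(0)|$.

Suppose the claim is false. Then there are channels of width $r_j\to0$, adapted potentials $V_j$, times $N_j\to\infty$ and orbits $Y_j,Y_j'$ such that $\Delta_j=|y_j(0)-y_j'(0)|\in(0,r_j)$ and
$$|y_j(t)-y_j'(t')|<2\Delta_j\quad\text{for all matched }t,t'\in[-N_j,N_j].\tag{11}$$

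By Lemma 5 and (8), along a subsequence $Y_j$ converges locally uniformly to an orbit in $\Lambda$. In the rest of this proof, $Z=(x,p)$ denotes this limit. The uniform graph property of $\Lambda_{V_j}$ gives $|Y_j(0)-Y_j'(0)|\le C\Delta_j$. The vector fields are uniformly Lipschitz. So, along a further subsequence,
$$(Y_j'-Y_j)/\Delta_j\to\zeta=(\xi,\eta)$$
locally uniformly on $\mathbb R$.

*The limit is an $\varepsilon$-Jacobi field.* Let $t$ range over a bounded interval. By Lemma 5, the parameters $S(y_j(t))$ and $S(y_j'(t))$ differ by $O(r_j)$, and both points satisfy $d<r_j/2$. Since $\ddot\gamma_j$ is bounded, the segment joining the two points in a chart satisfies $d<r_j/2+O(r_j^2)<r_j$.

On this segment $W_j=\varepsilon d^2$. Also $\dot\gamma_j(S(y_j(t)))\to\dot x(t)$ and $\|V_j-W_j\|\to0$. By (7), the Hessian of $V_j$ on the segment converges uniformly to the Hessian of $U_t$ at $x(t)$. Since $H$ is $C^2$, we may pass to the limit in the equation for $(Y_j'-Y_j)/\Delta_j$. The limit is the linearized system of $H-U_t$. Both orbits have energy $-\lambda(V_j)$ and $\nabla V_j\to0$, so $dH(\zeta)=0$.

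*The limit is bounded modulo $\dot Z$.* Fix $t$. By (7), $S$ is uniformly Lipschitz along the segment above, so the two parameters in fact differ by $O(\Delta_j)$. Hence $t$ is matched with a time $t_j'=t+O(\Delta_j)$. Along a subsequence,
$$\big(Y_j'(t_j')-Y_j(t)\big)/\Delta_j\to\zeta(t)+\theta\dot Z(t)$$
for some $\theta\in\mathbb R$.

The vector $y_j'(t_j')-y_j(t)$ is orthogonal to $\dot\gamma_j(S(y_j(t)))$. So the first component of this limit is $\Pi_t\xi(t)$. The graph property and (11) now give
$$[\zeta(t)]\le C|\Pi_t\xi(t)|\le2C\qquad(t\in\mathbb R).\tag{12}$$
At $t=0$ we get $|\Pi_0\xi(0)|=1$.

By (2) and (12), $\Pi_t\xi\in L^2(\mathbb R)$. By (12) again, $[\zeta(t)]\to0$ along sequences tending to $+\infty$ and to $-\infty$. Then (2) gives $\Pi_t\xi\equiv0$, a contradiction. ∎

## 5. Creating a closed orbit

For $k\in\mathbb N$, let $\mathcal R_k$ be the set of potentials $V$ for which some orbit in $\Lambda_V$ and some $P\ge1$ satisfy
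$$|y(P)-y(0)|\le e^{-k\sqrt P}.$$

**Proposition 7 (first perturbation).** *If $\Lambda$ contains no closed orbit, then for every $k$ the interior of $\mathcal R_k$ contains arbitrarily small potentials.*

*Proof.* Fix $\varepsilon$. For large $T_0$, choose a return $(Z,T)$ of least size $\delta$ among all returns with $1\le T\le T_0$. Since $\Lambda$ is compact, $\delta\to0$ as $T_0\to\infty$. Hence also $T\to\infty$.

This return defines a channel of width $r=\delta/10$. To check (6), take $s,t\in[0,T]$ at cyclic distance at least $1$.

* If both lie in $[1,T]$, then $|\gamma(s)-\gamma(t)|\ge|x(s)-x(t)|\ge\delta$ by minimality.
* If $s\in[0,1]$ and the cyclic distance is at least $2$, the $\mathbf n$-components of $\gamma(s)$ and $\gamma(t)$ differ by $\delta$.
* If the cyclic distance is at most $2$, use (5).

Let $V$ be any adapted potential, and let $Y$ be an orbit in $\Lambda_V$. Put $N=T^{2/3}$ and consider the blocks
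$$I_i=[t_i-2N,\,t_i+2N],\qquad t_i=5Ni,\qquad0\le i\le3T/N .$$
Call a block *good* if $Y$ is in the channel throughout it.

The $1$-neighborhoods of the blocks are disjoint and lie in an interval of length $16T$. By Lemma 4, the total of $\mathcal D^V$ on this interval is at most $Cr^2$. Each block that is not good accounts for more than $\kappa r^2$ of this total. So at most $C/\kappa$ blocks are not good. Since $T/N\to\infty$, more than $2T/N$ blocks are good when $T$ is large.

Hence there are two good blocks $I_i\ne I_j$ for which $S(y(t_i))$ and $S(y(t_j))$ are within $N/2$ of each other in $\mathbb R/T\mathbb Z$. On $I_j$ we have $\frac d{dt}S(y)\ge\frac12$. So there is $t'$ with $|t'-t_j|\le N$ and $S(y(t'))=S(y(t_i))$. The time $P=|t'-t_i|$ lies in $[1,16T]$.

Apply Lemma 6 to $Y(t_i+\cdot)$ and $Y(t'+\cdot)$. For large $T$,
$$|y(t')-y(t_i)|\le2^{-\lfloor T^{2/3}/N_0\rfloor}\le e^{-4k\sqrt T}\le e^{-k\sqrt P}.$$
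So every adapted potential lies in $\mathcal R_k$. These potentials have norm at most $C_0\varepsilon+\delta^2$ and include an open ball. Since $\varepsilon$ is arbitrary, the proposition follows. ∎

**Proposition 8 (second perturbation).** *Suppose that $\Lambda$ contains no closed orbit and that $0\in\mathcal R_k$ for every $k$. Then there are arbitrarily small potentials $W$ for which $\Lambda_W$ contains a periodic orbit.*

*Proof.* Fix $\varepsilon$ and take $k$ large. Let $P$ be a time witnessing $0\in\mathcal R_k$. Choose a return $(Z,T)$ that minimizes
$$e^{k\sqrt T}\,|x(T)-x(0)|$$
among returns with $1\le T\le P$. The minimum is at most $1$, so its size satisfies $0<\delta\le e^{-k}$. In particular $T\ge16$ for large $k$. By minimality,
$$|x(s+\tau)-x(s)|\ge\delta\,e^{k(\sqrt T-\sqrt\tau)}\qquad(s\in\mathbb R,\ 1\le\tau\le T).\tag{13}$$

Let $0\le s<t\le T$ with $\tau=t-s\in[1,T-1]$. We claim that
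$$|x(t)-x(s)|\ge e^{k/2}\delta .\tag{14}$$
If $\tau\le T-\sqrt T$, then $\sqrt T-\sqrt\tau\ge\frac12$, and (13) gives the claim.

Otherwise $\tau'=T-\tau$ lies in $[1,\sqrt T]$. Moreover $s\le\tau'$ and $t+\tau'=s+T$. By (13) and (4),
$$|x(t)-x(s)|\ge|x(t+\tau')-x(t)|-|x(s+T)-x(s)|\ge\delta\big(e^{k\sqrt T/2}-Ce^{C\sqrt T}\big).$$
This exceeds $e^{k/2}\delta$ for large $k$, which proves (14).

By (14) and (5), the return defines a channel of width $r=e^{k/2}\delta/20$. As $k\to\infty$, both $r$ and $\delta/r$ tend to $0$. Take $V=W$, and let $Y$ be an orbit in $\Lambda_W$. For large $k$, Lemma 4 gives
$$\mathcal D^W(y;t-1,t+1)\le C\delta^2\le\kappa r^2\qquad\text{for all }t .$$
So $Y$ is in the channel at all times.

Since $\frac d{dt}S(y)\ge\frac12$, there is $Q>0$ with $S(y(Q))=S(y(0))$. Lemma 6, with $N\to\infty$, gives $y(Q)=y(0)$. The graph property gives $Y(Q)=Y(0)$. Thus $Y$ is periodic, and $\|W\|\le C_0\varepsilon$. ∎

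**Proposition 9.** *The potentials $V$ for which $\Lambda_V$ contains a closed orbit are dense in $\mathcal V$.*

*Proof.* Suppose a nonempty open set $\mathcal U\subset\mathcal V$ contains no such potential. Apply Proposition 7 at each point of $\mathcal U$. It shows that the interior of each $\mathcal R_k$ is dense in $\mathcal U$. By Baire's theorem, some $V\in\mathcal U$ belongs to every $\mathcal R_k$. Proposition 8, applied at $V$, contradicts the choice of $\mathcal U$. ∎

## 6. Proof of Theorem A and Corollary C

**Density.** By Proposition 9, it suffices to assume that $\Lambda$ contains a closed orbit $\Gamma$ and to find arbitrarily small $W\in\mathcal O$. In Case I this step is due to Contreras and Iturriaga [CI]. The following argument covers both cases.

By Lemma 2(e), the projection $\gamma$ of $\Gamma$ is a point or an embedded $C^2$ circle. Let $d=\operatorname{dist}(\cdot,\gamma)$. Fix $r$ so small that $d^2$ is $C^2$ on $\{d<3r\}$, and put $W=\varepsilon r^2\psi(d^2/r^2)$. Then $\|W\|=O(\varepsilon)$ and $\lambda(W)=0$.

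Let $Y$ be an orbit in $\mathcal N_W$. Its segments minimize $\mathcal D^W$, so $\int_{\mathbb R}W(y)\,dt<\infty$. Hence $d(y(t_j^\pm))\to0$ along some sequences $t_j^\pm\to\pm\infty$. Compare $y$ with a trajectory that gets onto $\gamma$, follows it, and gets off. By Lemma 2(c), this gives $\mathcal D^W(y;t_j^-,t_j^+)\to0$.

So $y$ lies in $\gamma$, where $\nabla W=0$, and has zero defect. Thus $Y$ lies in $\Lambda$, and the graph property shows that it is $\Gamma$. Therefore $\mathcal N_W=\Gamma$.

Along $\Gamma$, the linearized system of $H_W$ is that of $H-U_t$. Suppose $\Gamma$ is not hyperbolic. Take an eigenvector for an imaginary eigenvalue if $\Gamma$ is an equilibrium. If $\Gamma$ is periodic, take one for a multiplier of modulus one on $\ker dH/\mathbb R\dot Z$.

Its real or imaginary part gives an $\varepsilon$-Jacobi field $\zeta$, not a multiple of $\dot Z$, for which $[\zeta]$ is bounded and $\Pi_t\xi$ is almost periodic. By (2), $\Pi_t\xi\in L^2(\mathbb R)$, so it vanishes identically. This contradicts the last statement of Lemma 3. Hence $W\in\mathcal O$.

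**Openness.** Let $V\in\mathcal O$ and $\Gamma=\mathcal N_V$. Hyperbolic closed orbits persist and are locally maximal under $C^1$ perturbations of the vector field [KH]. So $\Gamma$ has a neighborhood with the following property. For $V'$ near $V$ and $E$ near $-\lambda(V)$, this neighborhood contains at most one complete orbit of $H_{V'}$ of energy $E$, and that orbit is closed and hyperbolic.

By Lemma 2(b), for $V'$ near $V$ the set $\mathcal N_{V'}$ is nonempty, lies in this neighborhood, and has energy $-\lambda(V')$. Since $\lambda$ is continuous, $V'\in\mathcal O$. This proves Theorem A. ∎

**Proof of Corollary C.** We follow Massart [Mas]. Represent $H^1(M,\mathbb R)$ by a finite-dimensional space of smooth closed forms, and take a dense sequence $(\omega_i)$ in it. Apply Theorem A to each Tonelli Lagrangian $\ell-\omega_i$, and intersect the resulting open dense sets of potentials.

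The proofs of semicontinuity and openness apply unchanged to perturbations by small forms from this space. Here $\lambda$ is continuous in the form because it is finite and concave. So, for $V$ in the intersection, the conclusion holds on a neighborhood of every $\omega_i$. ∎

## 7. Proof of Theorem B

Normalize so that $V=0$ and $\lambda(0)=0$. Then $\Lambda=\mathcal N=\Gamma$. Let $\gamma$ be the projection of $\Gamma$, parametrized by time.

A closed trajectory of mean cost $0$, repeated periodically, has zero defect. It is therefore a minimizer on every interval. By Lemma 1(a) it lifts to an orbit in $\Lambda$. This proves the uniqueness statement.

Let $Y=(y,q)$ be the lift of a minimizer on $[0,T]$ with endpoints in $K$. By Lemma 1(a), $Y$ lies in $\hat K$ and $\mathcal D(y;0,T)\le C$. The estimates are trivial for bounded $T$, so let $T$ be large.

**Step 1: connections of prescribed duration.** For small $\rho$ and large $t$, any two points within $\rho$ of $\gamma$ are joined in time exactly $t$ with defect at most
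$$C(\rho^2+1/t).\tag{15}$$
Indeed, by Lemma 2(c), getting onto $\gamma$ and off it costs $C\rho^2$. At an equilibrium we simply wait. On a periodic orbit, we can go from $\gamma(s)$ to $\gamma(s+1+\theta)$ in time $1$ with defect $C\theta^2$. Repeating this $\lfloor t\rfloor-2$ times with $\theta=O(1/t)$ corrects any phase.

**Step 2: trapping.** We show that for each $\rho>0$ there is $L$, independent of $T$ and $Y$, such that
$$\operatorname{dist}(Y(t),\Gamma)<\rho\qquad(L\le t\le T-L).\tag{16}$$

Since $\Lambda=\Gamma$, compactness gives $\alpha,L_1>0$ with this property: an orbit in $\hat K$ with defect at most $\alpha$ on $[t-L_1,t+L_1]$ is within $\rho$ of $\Gamma$ at time $t$. Choose $\rho'$ and $t_0$ so that the bound (15) with radius $\rho'$ is at most $\alpha$ for all $t\ge t_0$.

The same compactness property holds for $\rho'$, and the total defect of $Y$ is bounded. So there is a constant $L_2$, and there are times $t_1\le L_2$ and $t_2\ge T-L_2$ at which $Y$ is within $\rho'$ of $\Gamma$. If $T\ge2L_2+t_0$, optimality and Step 1 give $\mathcal D(y;t_1,t_2)\le\alpha$. This proves (16) with $L=L_1+L_2$.

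**Step 3: the exponential rate.** We use the standard local estimate at a hyperbolic closed orbit [KH]. An orbit that stays in a small neighborhood during $[t_1,t_2]$ is within $C(e^{-\nu(t-t_1)}+e^{-\nu(t_2-t)})$ of the closed orbit at time $t$. If $\Gamma$ is an equilibrium, this and (16) finish the proof.

If $\Gamma$ is periodic, it continues to a $C^1$ family of hyperbolic periodic orbits $\Gamma_E\subset\{H=E\}$. The local estimate holds uniformly in these energy levels. By (16), the energy $E=H(Y)$ is as small as we wish. Therefore
$$\operatorname{dist}(Y(t),\Gamma)\le C\big(e^{-\nu t}+e^{-\nu(T-t)}+|E|\big)\qquad(0\le t\le T).\tag{17}$$

**Step 4: the energy.** Bound the defect of the middle third from below by Lemma 2(a). Bound it from above by optimality, (15) and (17). This gives
$$cTE^2\le\mathcal D(y;T/3,2T/3)\le C\big(E^2+e^{-2\nu T/3}+1/T\big).$$
For large $T$ it follows that $|E|\le C/T$. Substituting in (17) completes the proof. ∎

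## References

[CZ] Q. Chen, Z.-X. Zhu, *Hyperbolic periodic orbits and optimal $1/t$ convergence of the Lax–Oleinik semigroup*, arXiv:2611.03505.

[Co1] G. Contreras, *Ground states are generically a periodic orbit*, Invent. Math. 205 (2016).

[Co2] G. Contreras, *Proof of the $C^2$ Mañé's conjecture on surfaces*, arXiv:2408.01009.

[CFR] G. Contreras, A. Figalli, L. Rifford, *Generic hyperbolicity of Aubry sets on surfaces*, Invent. Math. 200 (2015).

[CI] G. Contreras, R. Iturriaga, *Convex Hamiltonians without conjugate points*, Ergodic Theory Dynam. Systems 19 (1999).

[EGPZ] C. Esteve-Yagüe, B. Geshkovski, D. Pighin, E. Zuazua, *Turnpike in Lipschitz-nonlinear optimal control*, arXiv:2011.11091.

[Fa] A. Fathi, *Weak KAM Theorem in Lagrangian Dynamics*, lecture notes, 2008.

[FR] A. Figalli, L. Rifford, *Closing Aubry sets I* and *II*, Comm. Pure Appl. Math. 68 (2015).

[HLMXZ] W. Huang, Z. Lian, X. Ma, L. Xu, Y. Zhang, *Ergodic optimization theory for a class of typical maps*, arXiv:1904.01915.

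[KH] A. Katok, B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, Cambridge University Press, 1995.

[Ma1] R. Mañé, *Generic properties and problems of minimizing measures of Lagrangian systems*, Nonlinearity 9 (1996).

[Ma2] R. Mañé, *Lagrangian flows: the dynamics of globally minimizing orbits*, Bol. Soc. Brasil. Mat. 28 (1997).

[Mas] D. Massart, *Two remarks about Mañé's conjecture*, arXiv:0909.3378.

[Mat] J. Mather, *Action minimizing invariant measures for positive definite Lagrangian systems*, Math. Z. 207 (1991).

[Mo] I. D. Morris, *Maximizing measures of generic Hölder functions have zero entropy*, Nonlinearity 21 (2008).

[Tr] E. Trélat, *Linear turnpike theorem*, arXiv:2010.13605.

[TZ] E. Trélat, E. Zuazua, *The turnpike property in finite-dimensional nonlinear optimal control*, J. Differential Equations 258 (2015).

[TZ2] E. Trélat, E. Zuazua, *Turnpike in optimal control and beyond: a survey*, arXiv:2503.20342.

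[YH] G. Yuan, B. R. Hunt, *Optimal orbits of hyperbolic systems*, Nonlinearity 12 (1999).

[Za] A. J. Zaslavski, *Turnpike Properties in the Calculus of Variations and Optimal Control*, Springer, 2006.
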